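\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\RA{\mathbb{R}^{\mathcal A}}
\def\tB{{}^t\!B}
\def\eps{\varepsilon}
\def\Jac{\operatorname{Jac}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Recurrence and transience on periodic translation surfaces]{Recurrence and transience of linear flows on periodic translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the linear flow on a typical $\Z^k$-cover without drift of a translation surface of genus $g>k$ is recurrent in almost every direction if the sum $\theta_2+\dots+\theta_{k+1}$ of Kontsevich--Zorich exponents is smaller than $1$, and transient in almost every direction if this sum is larger than $1$. In particular, there exist transient $\Z^2$-covers without drift.
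\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Periodic translation surfaces}

A \emph{periodic translation surface} is a regular cover $\widetilde X$, with group $\Z^k$, of a compact translation surface $(X,\omega)$ of genus $g$. Our covers are connected and unramified. Each is given by a surjective homomorphism $\rho:H_1(X,\Z)\to\Z^k$, whose coordinates span a $k$-dimensional subspace $V$ of $H^1(X,\R)$. In every direction, the linear flow of $X$ lifts to an area-preserving flow $\phi_t$ on $\widetilde X$. This flow is \emph{recurrent} if almost every orbit comes back arbitrarily close to its starting point at arbitrarily large times. It is \emph{transient} if almost every orbit tends to infinity. Its return map to a transversal is a skew product over an interval exchange map (i.e.m.). The position of an orbit is thus a Birkhoff sum of a step function with values in $\Z^k$, a deterministic analogue of a random walk.

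The mean of this step function vanishes in all directions exactly when
\begin{equation}\label{eqdrift}
\int_X\chi\wedge\omega=0\qquad\text{for all }\chi\in V .
\end{equation}
The cover is then said to have \emph{no drift}. A cover with drift is transient in almost every direction, by the ergodic theorem. For $k=1$, a cover without drift is recurrent in almost every direction \cite{At,HW}. Whether this remains true for $k\ge2$, and what should replace it otherwise, has been an open question. For $k=2$, recurrence would follow from a central limit theorem \cite{Co,Sch}. But the Birkhoff sums considered here are governed instead by the positive Lyapunov exponents
$$1=\theta_1>\theta_2>\dots>\theta_g>0$$
of the Kontsevich--Zorich cocycle \cite{Zo1,Zo2,Fo,AV,DHL}.

Two sufficient conditions for recurrence are known. The first, due to Chevallier and Conze \cite{CC}, is that the Birkhoff sums grow slowly enough. The second is that there are enough cylinders which lift to cylinders. It was used by Hubert, Leli\`evre and Troubetzkoy \cite{HLT} and by Avila and Hubert \cite{AH} for the wind-tree model, and by Fr\k{a}czek and Hubert \cite{FH} for its generalizations. Delecroix \cite{De} found transient directions for wind-tree models, but they form a set of measure zero. We refer to \cite{DHV} for an account of the subject. As far as we know, no cover without drift has been shown to be transient for a set of directions of positive measure.

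Our main result, Theorem \ref{thmcover}, is an analogue of P\'olya's dichotomy in which a sum of exponents plays the role of half the dimension. Put
$$\Theta_l=\theta_2+\dots+\theta_l\quad(2\le l\le g),\qquad\Theta_1=0 .$$
For fixed $\rho$, condition \eqref{eqdrift} is linear in the periods of $\omega$, so the surfaces without drift in a stratum carry a Lebesgue measure class. The following is a special case of the main result.

\begin{theorem}\label{thmintro}
Assume that $V$ is isotropic for the intersection form. For almost every surface without drift in a connected component of a stratum, and for almost every direction, the linear flow on $\widetilde X$ is recurrent if $\Theta_{k+1}<1$ and transient if $\Theta_{k+1}>1$.
\end{theorem}

\begin{corollary}\label{corZ2}
In every genus $g\ge4$ there are translation surfaces with a $\Z^2$-cover without drift which is transient in almost every direction. They can be chosen in $\mathcal H^{hyp}(g-1,g-1)$, and such that, for almost every direction and almost every point $p$,
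$$\liminf_{t\to+\infty}\frac{\log\dist(p,\phi_tp)}{\log t}=\theta_3 .$$
\end{corollary}

The same method applies to almost every i.e.m., with no constraint on the lengths. Let $T$ act on $(0,1)$ with length vector $\lambda$, and let $c_n(x)$ be the vector which counts the visits of $x,\dots,T^{n-1}x$ to the exchanged intervals. Zorich \cite{Zo1} showed that the largest values of the discrepancy $D_n(x)=c_n(x)-n\lambda$ are of order $n^{\theta_2}$. The next result describes its smallest values.

\begin{theorem}\label{thmiem}
Fix irreducible combinatorial data of genus $g$. The following holds for almost every $\lambda$ and almost every $x$.
\begin{enumerate}
\item If $\Theta_g<1$, then $\liminf|D_n(x)|=0$.
\item If $\Theta_g>1$, let $l$ be the smallest integer with $\Theta_l>1$. Then
$$\liminf_{n\to\infty}\frac{\log|D_n(x)|}{\log n}\ge\theta_l ,$$
with equality if $\Theta_{l-1}<1$.
\end{enumerate}
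\end{theorem}

For the permutation which reverses the order of $d$ intervals, $\Theta_g$ equals $(g-1)^2/(2g-1)$ if $d=2g$ and $(g-1)/2$ if $d=2g+1$ \cite{EKZ}. The discrepancy is therefore recurrent for $d\le6$ and tends to infinity for $d\ge8$.

The recurrence statements come from the argument of \cite{CC} and known bounds on deviations. The new part is transience. It rests on the idea by which Marmi and Yoccoz \cite[\S3.9]{MY} proved that solutions of the cohomological equation are H\"older continuous: the increments of a solution over the intervals produced by the Rauzy--Veech algorithm are transported, up to small errors, by the dual of the Kontsevich--Zorich cocycle. They use this to show that the increments are small. We use it in the opposite direction.

Suppose that two i.e.m.\ have orbit segments of length $N$ which are ordered in the same way. The difference of the two orbits solves a cohomological equation, whose datum depends linearly on the difference of the length vectors. Its increments at scale $1/N$ are small because both orbits are well distributed. Hence the difference of the length vectors lies in a thin parallelepiped. The section of this parallelepiped by the parameters without drift has small volume when $V$ is strongly expanded. We then count the orbit segments which come back near the origin and apply the Borel--Cantelli lemma. To get the right rate of escape we look at the orbit only at widely spaced times, as Dvoretzky and Erd\H{o}s \cite{DE} did for random walks.

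We do not decide the case where the relevant sum of exponents equals $1$. Nor do we obtain information on a prescribed surface. Symmetric families can behave differently from typical surfaces: the wind-tree model is recurrent although its two exponents add up to $4/3$ \cite{AH,DHL}.

\subsection{Summary of the contents}

Section 2 recalls the Rauzy--Veech algorithm, suspensions and Lyapunov exponents.

Section 3 deals with Birkhoff sums of step functions. We introduce two diophantine conditions (section 3.1), derive their consequences for orbits (section 3.2) and recall the recurrence criterion (section 3.3). The basic transience result, Theorem \ref{thmescape}, is stated in section 3.4. Its proof combines a count of orbit segments (section 3.5), the estimate on increments (section 3.6) and a volume computation (section 3.7). It is completed in section 3.8.

Section 4 checks that the diophantine conditions hold almost everywhere and deduces the results stated above. The theory of $SL(2,\R)$-orbit closures is needed only for covers, in sections 4.4 and 4.5.

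\section{Background on interval exchange maps}

\subsection{Interval exchange maps}

We refer to \cite{Yo} for the facts recalled in sections 2.1--2.3. Let $\A$ be an alphabet with $d$ letters. Let $\pi=(\pi_t,\pi_b)$ be a pair of bijections from $\A$ to $\{1,\dots,d\}$, which we view as a top row and a bottom row. It is always assumed to be irreducible: no proper nonempty set of letters is an initial segment of both rows. For $w\in\RA$ put
$$\ell^t_\alpha(w)=\sum_{\pi_t\beta<\pi_t\alpha}w_\beta,\qquad \ell^b_\alpha(w)=\sum_{\pi_b\beta<\pi_b\alpha}w_\beta,\qquad(\Omega w)_\alpha=\ell^b_\alpha(w)-\ell^t_\alpha(w).$$
Given a positive vector $\lambda$, the i.e.m.\ $T=T_\lambda$ acts on $I=(0,\sum\lambda_\alpha)$. It translates $I^t_\alpha=\ell^t_\alpha(\lambda)+(0,\lambda_\alpha)$ by $(\Omega\lambda)_\alpha$ onto $I^b_\alpha=\ell^b_\alpha(\lambda)+(0,\lambda_\alpha)$. We write $\Delta$ for the simplex of positive vectors with sum $1$.

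A \emph{connection} is a finite orbit from a singularity of $T^{-1}$ to a singularity of $T$. A map with no connection has no periodic orbit. We only consider points whose orbit is defined for all positive and negative times; this discards a countable set.

A \emph{segment} of length $n$ is a piece of orbit $(x_0,\dots,x_n)$. Its \emph{itinerary} is the word $\alpha_0\cdots\alpha_{n-1}$ defined by $x_i\in I^t_{\alpha_i}$. Its \emph{visit vector} $c_n(x_0)\in\Z^\A$ counts the letters of this word. A vector $\chi\in\RA$ is identified with the function equal to $\chi_\alpha$ on $I^t_\alpha$. Its Birkhoff sums are $S_n\chi(x)=\langle\chi,c_n(x)\rangle$, and its mean is zero when $\chi\perp\lambda$.

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the maximum norm and the associated operator norm. The factor by which a matrix $B$ multiplies Euclidean volumes in a subspace $V$ is denoted by $\Jac(B|V)$.

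\subsection{The Rauzy--Veech algorithm}

Let $T$ have no connection, and let $\alpha_t,\alpha_b$ be the last letters of the two rows. One step of the algorithm removes from $I$ the shorter of $I^t_{\alpha_t}$ and $I^b_{\alpha_b}$, and takes the first return map. The letter of the longer interval \emph{wins}, and only its length changes. Iteration gives maps $T(m)$ on intervals $I(m)$ with left endpoint $0$, with data $\pi(m),\lambda(m)$ and exchanged intervals $I^t_\alpha(m)$.

For $m\le n$, let $B_{\alpha\beta}(m,n)$ be the number of visits of $I^t_\alpha(n)$ to $I^t_\beta(m)$, under $T(m)$, before it returns to $I(n)$. These matrices form the Kontsevich--Zorich cocycle. They have determinant $1$ and satisfy
\begin{equation}\label{eqcocycle}
\lambda(m)=\tB(m,n)\lambda(n),\qquad B(m,n)\,\Omega(\pi(m))\,\tB(m,n)=\Omega(\pi(n)).
\end{equation}
Each step adds one row of $B(0,m)$ to another. If $[m,n]$ can be cut into $2d$ intervals in each of which every letter wins, then all entries of $B(m,n)$ are positive \cite[\S1.2.4]{MMY}.

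The \emph{path} of length $m$ is the list of the first $m$ winners. It determines $\pi(m)$ and $B(0,m)$. The length vectors with a given path form the open cone $\tB(0,m)\R_{>0}^{\A}$.

The return time of $I^t_\alpha(m)$ to $I(m)$ is $B_\alpha(0,m)=\sum_\beta B_{\alpha\beta}(0,m)$. The intervals $T^jI^t_\alpha(m)$, $0\le j<B_\alpha(0,m)$, are the \emph{floors} of the \emph{tower} of level $m$ and name $\alpha$. The floors of level $m$ partition $I$, up to finitely many points. A \emph{passage} through the tower is a segment of length $B_\alpha(0,m)$ which starts in $I^t_\alpha(m)$. Its itinerary depends only on the path, and the Birkhoff sum of $\chi$ along it is $(B(0,m)\chi)_\alpha$.

\begin{lemma}\label{lemfloor}
For each path of length $m$ and each letter $\alpha$, there is $j<B_\alpha(0,m)$ such that the floor $T^jI^t_\alpha(m)$ has the same left endpoint as $I^t_\alpha$. Let $c$ be the visit vector of the first $j$ steps of a passage through this tower. For every $w\in\RA$, the vector $w(m)=\tB(0,m)^{-1}w$ satisfies
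$$\ell^t_\alpha(w(m))=\ell^t_\alpha(w)-\langle c,\Omega w\rangle,\qquad \ell^b_\alpha(w(m))=\ell^t_\alpha(w(m))+(B(0,m)\Omega w)_\alpha ,$$
where the forms evaluated at $w(m)$ are those of $\pi(m)$.
\end{lemma}

\begin{proof}
The intervals $I^t_\alpha(m+1)$ and $I^t_\alpha(m)$ have the same left endpoint, except when $\alpha$ is the last top letter and the last bottom letter wins. In that case $T(m)$ maps $I^t_\alpha(m+1)$ onto $I^t_\alpha(m)$ before it returns to $I(m+1)$. In both cases, the new tower of name $\alpha$ contains a left part of every floor of the old one. The first assertion follows by induction, with $j$ depending only on the path and on $\alpha$. It gives the first formula when $w$ is in the open cone of the path, hence for all $w$ by linearity. The second formula follows from \eqref{eqcocycle}.
\end{proof}

\subsection{Suspensions and covers}\label{sssusp}

Let $\tau\in\RA$, and put $a_i=\sum_{\pi_t\alpha\le i}\tau_\alpha$ and $b_i=\sum_{\pi_b\alpha\le i}\tau_\alpha$ for $0\le i\le d$. Assume that $a_i>0>b_i$ for $0<i<d$. Veech's zippered rectangles \cite{Ve} give a translation surface $X$, with marked points, in which $I$ is a horizontal segment and $T$ is the return map of the vertical flow. The return time on $I^t_\alpha$ is
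\begin{equation}\label{eqheight}
h_\alpha=a_{\pi_t\alpha-1}-b_{\pi_b\alpha-1}=a_{\pi_t\alpha}-b_{\pi_b\alpha}.
\end{equation}
For $0\le i\le d$, the $i$-th endpoint of the top partition is joined to a marked point by a vertical segment of length $|a_i|$. The same holds for the bottom partition, with $|b_i|$. The vector $\lambda+\sqrt{-1}\,\tau$ gives period coordinates on the stratum, and every surface without vertical saddle connection arises in this way. The same surface is a suspension of $T(m)$, with return times $h(m)=B(0,m)h$.

Follow the vertical flow from $I^t_\alpha$ until it returns, and close up inside $I$. Evaluation on these $d$ loops identifies $H^1(X,\R)$ with the image of $\Omega$. Up to signs, the intersection form becomes $(\Omega w,\Omega w')\mapsto\langle w,\Omega w'\rangle$, and $\int\chi\wedge\omega$ becomes $\langle\chi,\lambda+\sqrt{-1}\,\tau\rangle$. The same construction at level $m$ represents the class $\chi$ by $B(0,m)\chi$.

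For a cover $\widetilde X$, the return map to the preimage of $I$ is $(x,z)\mapsto(Tx,z+\varphi(x))$. The coordinates of $\varphi:I\to\Z^k$ are those of $\rho$, and form a basis of $V$. There is no drift when $\lambda$ and $\tau$ are orthogonal to $V$. The time of the $n$-th return is comparable to $n$. Up to an additive constant, the distance to the starting point at that time is comparable to $|S_n\varphi|$.

\subsection{Lyapunov exponents}\label{ssLyap}

Put $\theta_{g+1}=0$. By Oseledets' theorem and \cite{Zo1,Fo,AV}, for almost every $\lambda\in\Delta$ there is a filtration
$$\RA=F_1\supset F_2=\lambda^\perp\supset\dots\supset F_{g+1},\qquad\operatorname{codim}F_j=j-1,$$
with two properties. First, $|B(0,m)v|\le\|B(0,m)\|^{\theta_j+o(1)}$ for $v\in F_j$. Second, if $V\subset F_2$ has dimension $k\le g-1$ and $V\cap F_{k+2}=0$, then $\Jac(B(0,m)|V)=\|B(0,m)\|^{\Theta_{k+1}+o(1)}$. The numbers $\pm\theta_j$, $1\le j\le g$, are also the exponents of the Hodge bundle over the Teichm\"uller flow, for the Masur--Veech measure of the corresponding component of a stratum.

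\section{Birkhoff sums of step functions}

\subsection{Two diophantine conditions}

Let $\lambda\in\Delta$ be such that $T=T_\lambda$ has no connection. For a real number $R\ge1$, let $m(R)$ be the smallest $m$ with $\|B(0,m)\|\ge R$. We call $m(R)$ the level of \emph{scale} $R$. We write $B[R]$, $B_\alpha[R]$, $\lambda[R]$, $I[R]$, $T[R]$ for the objects of that level. One has $R\le\|B[R]\|<2R$. Every $o(1)$ in the next two definitions refers to $R\to\infty$.

\begin{definition}
The map $T$ is \emph{balanced} if it has no connection and, for every letter $\alpha$,
$$B_\alpha[R]=R^{1+o(1)},\qquad\lambda_\alpha[R]=R^{-1+o(1)}.$$
\end{definition}

This is a form of the first condition in the definition of Roth type \cite{MMY,MY}.

\begin{definition}
Let $\kappa_1\ge\dots\ge\kappa_k>0$. A subspace $V\subset\lambda^\perp$ is \emph{regular with exponents} $\kappa_1,\dots,\kappa_k$ if it has an orthonormal basis $v_1,\dots,v_k$ such that
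$$|B[R]v_j|\le R^{\kappa_j+o(1)},\qquad\Jac(B[R]|V)\ge R^{\kappa_1+\dots+\kappa_k-o(1)} .$$
\end{definition}

\subsection{Space and time decompositions}

\begin{lemma}\label{lemorbit}
Let $T$ be balanced and let $\eps>0$. The following holds for all large $R$.
\begin{enumerate}
\item Every segment of length at least $R^{1+\eps}$ contains a passage through each tower of scale $R$.
\item Every segment of length at least $R/2$ meets every interval of length $R^{-1+\eps}$ in $I$.
\item An interval whose points have a common itinerary of length at least $R/2$ has length at most $R^{-1+\eps}$.
\end{enumerate}
Moreover, if $\kappa\ge0$ and $|B[R]\chi|\le R^{\kappa+o(1)}$, then $\sup|S_n\chi|\le n^{\kappa+o(1)}$.
\end{lemma}

\begin{proof}
For fixed $\eps'>0$ and large $R$, every length decreases between the scales $R$ and $R^{1+\eps'}$, so every letter wins. Using this $2d$ times, we see that the matrix between the scales $R$ and $R'=R^{1+\eps/2}$ is positive. A segment of length at least $4R'$ contains a passage of scale $R'$, and (1) follows.

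An interval of length $R^{-1+\eps}$ contains a floor of scale $R^{1-\eps/2}$. So (2) follows from (1), applied at that scale with $\eps/2$ in place of $\eps$.

Let $J$ be as in (3) and let $y\in J$. By (2), some iterate $T^j$ translates $J$ into $I$ and takes $y$ within $R^{-1+\eps}$ of the right endpoint of $I$. Thus $y$ is within $R^{-1+\eps}$ of the right endpoint of $J$, which proves (3).

For the last assertion we use the time decomposition of \cite[\S3.7]{MY}. Take $R_0$ large and $R_{i+1}=R_i^{1+\eps}$. A passage of scale $R_{i+1}$ consists of at most $R_i^{2\eps}$ passages of scale $R_i$. Cut a segment of length $n$ at its visits to the intervals $I[R_i]$, starting with the largest $i$. This gives at most $2R_i^{2\eps}$ passages of scale $R_i$ for each $i$, and at most $4R_0$ single steps. Only scales $R_i\le n^{1+o(1)}$ occur. Hence $\sup|S_n\chi|\le n^{\kappa+2\eps+o(1)}$, for every $\eps>0$.
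\end{proof}

\subsection{The recurrence criterion}

The next lemma is a version of the criterion of Chevallier and Conze \cite{CC}, with a different rate for each coordinate.

\begin{lemma}\label{lemrec}
Let $v=(v_1,\dots,v_k)$ be step functions with $\sup|S_nv_j|\le n^{\kappa_j+o(1)}$, where $\kappa_j\ge0$ and $\sum\kappa_j<1$. Then $\liminf|S_nv(x)|=0$ for almost every $x$.
\end{lemma}

\begin{proof}
For $r>0$, let $E$ be the set of $x$ such that $|S_nv(x)|>r$ for all $n\ge1$. For any $x$, the values $S_iv(x)$ at the times $i<N$ with $T^ix\in E$ are $r$-separated. They lie in a box with sides $N^{\kappa_j+o(1)}$, so there are $o(N)$ such times, uniformly in $x$. Integration over $x$ shows that $E$ has measure zero.

Thus $\inf_{n\ge1}|S_nv|=0$ at every point of almost every orbit. Concatenating segments on which the sums are smaller than $r/2,r/4,\dots$ gives infinitely many $n$ with $|S_nv(x)|<r$.
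\end{proof}

\subsection{Escape of Birkhoff sums}

Fix a subspace $V\subset\RA$ of dimension $k$ such that $\Delta_V=\Delta\cap V^\perp$ is not empty. Let $\nu$ be Lebesgue measure on the affine hull of $\Delta_V$, which has dimension $d-k-1$. Let $P_V$ be the orthogonal projection on $V$. The coordinates of $P_Vc_n(x)$ in an orthonormal basis of $V$ are the Birkhoff sums of the basis vectors.

\begin{theorem}\label{thmescape}
Let $\kappa_1\ge\dots\ge\kappa_k>0$ have sum $\Theta>1$. For $\nu$-almost every $\lambda\in\Delta_V$ the following holds. If $T_\lambda$ is balanced and $V$ is regular with exponents $\kappa_1,\dots,\kappa_k$, then for almost every $x$
$$\liminf_{n\to\infty}\frac{\log|P_Vc_n(x)|}{\log n}\ge\kappa_k .$$
\end{theorem}

The proof occupies sections 3.5--3.8.

\subsection{Counting patterns}

The \emph{pattern} of a segment $(x_0,\dots,x_p)$ of distinct points consists of its itinerary and of the order in which its points lie in the interval.

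\begin{lemma}\label{lempattern}
Fix $\pi$ and a vector $c\in\Z_{\ge0}^\A$ with sum $p$. The segments with visit vector $c$, for all i.e.m.\ with combinatorial data $\pi$, have at most $(p+1)^2$ different patterns.
\end{lemma}

\begin{proof}
Rank the $p+1$ points from left to right. We show that the ranks of $x_0$ and $x_p$ determine the pattern. The ranks other than that of $x_p$ split into consecutive top blocks of sizes $c_\alpha$, in the order $\pi_t$. The ranks other than that of $x_0$ split into consecutive bottom blocks of the same sizes, in the order $\pi_b$. The map sends the top block of name $\alpha$ increasingly onto the bottom block of name $\alpha$. Starting from $x_0$, we recover successively all letters and all ranks.
\end{proof}

For closed orbits, this is the usual description by a discrete interval exchange; see for instance \cite{FZ}.

\subsection{The estimate on increments}

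In the next proposition the length vectors need not be normalized.

\begin{proposition}\label{propincr}
Let $T=T_\lambda$ and $T'=T_{\lambda'}$ have the same combinatorial data, and assume that $T$ has no connection. Let $(x_i)_{0\le i\le p}$ and $(x'_i)_{0\le i\le p}$ be segments of $T$ and $T'$ with the same pattern. Assume that each of them cuts its interval into pieces of length at most $\eta$. Assume also that $(x_i)$ contains a passage through each tower of level $m$ of $T$, and has $K$ points in $I(m)$. Then
$$\|\tB(0,m)^{-1}(\lambda'-\lambda)\|\le(4K+6)\,\eta .$$
\end{proposition}

\begin{proof}
Put $w=\lambda'-\lambda$, $w(m)=\tB(0,m)^{-1}w$ and $\psi(x_i)=x'_i-x_i$. Since the itineraries agree, $\psi$ solves the cohomological equation
\begin{equation}\label{eqcohom}
\psi\circ T-\psi=\Omega w\qquad\text{at the points }x_0,\dots,x_{p-1}.
\end{equation}
Fix a letter $\alpha$ and a passage $(x_a,\dots,x_{a'})$ through the tower of name $\alpha$. Let $j$ be given by Lemma \ref{lemfloor}, and put $e=\psi(x_{a+j})-\ell^t_\alpha(w)$. Summing \eqref{eqcohom} along the passage, we get from that lemma
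\begin{equation}\label{eqincr}
\ell^t_\alpha(w(m))=\psi(x_a)-e,\qquad\ell^b_\alpha(w(m))=\psi(x_{a'})-e .
\end{equation}

The point $x_a$ lies in $I(m)$, so it is among the $K$ leftmost points of its segment. The same is then true of $x'_a$. Both lie in $(0,K\eta]$, and so $|\psi(x_a)|\le K\eta$. Likewise $|\psi(x_{a'})|\le K\eta$.

The number $e$ is the difference of the lengths of the two intervals
$$(\ell^t_\alpha(\lambda'),x'_{a+j})\qquad\text{and}\qquad(\ell^t_\alpha(\lambda),x_{a+j}).$$
For $i<p$, the $i$-th point of either segment lies in the corresponding interval exactly when it has letter $\alpha$ and lies to the left of the point of index $a+j$. This condition depends only on the pattern. The second interval is contained in a single floor. Between two visits to a floor the orbit goes through $I(m)$, so there are at most $K+1$ such indices. Allowing for the index $p$, each interval contains at most $K+2$ points of its segment. Both lengths are thus at most $(K+3)\eta$, and so is $|e|$.

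All the numbers in \eqref{eqincr} are therefore bounded by $(2K+3)\eta$. No letter is last in both rows of $\pi(m)$. So each coordinate of $w(m)$ is a difference of two of these numbers, and the estimate follows.
\end{proof}

\begin{remark}
Up to the errors $e$, formula \eqref{eqincr} says that the increments of $\psi$ over the intervals of level $m$ form the vector $\tB(0,m)^{-1}w$. This is the counterpart, for a solution defined only on a finite orbit, of the relation between increments in \cite[\S3.9]{MY}.
\end{remark}

\subsection{Sections of parallelepipeds}

Let $\lambda\in\Delta_V$ be such that $T_\lambda$ has no connection. Denote by $\Pi(\lambda,R,\eta)$ the set of $\lambda'$ in the affine hull of $\Delta_V$ such that $\|\tB[R]^{-1}(\lambda'-\lambda)\|\le\eta$. Here $B[R]$ is the matrix associated to $\lambda$.

\begin{lemma}\label{lemvol}
There is a constant $C$, depending only on $V$, such that
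$$\frac{C^{-1}\,\eta^{d-k-1}}{R\,\Jac(B[R]|V)}\le\nu\big(\Pi(\lambda,R,\eta)\big)\le\frac{C\,\eta^{d-k-1}\,\|\lambda[R]\|}{\Jac(B[R]|V)} .$$
\end{lemma}

\begin{proof}
Write $B=B[R]$, $\mathbf 1=(1,\dots,1)$ and $W=\R\mathbf 1\oplus V$. The set $\Pi-\lambda$ is the image under $\tB$ of the section of the cube $[-\eta,\eta]^\A$ by $(BW)^\perp$. This section has volume comparable to $\eta^{d-k-1}$.

The map $\tB:(BW)^\perp\to W^\perp$ is adjoint to the map $\RA/W\to\RA/BW$ induced by $B$. As $\det B=1$, its Jacobian is the inverse of
$$\Jac(B|W)=\Jac(B|V)\,\frac{\dist(B\mathbf 1,BV)}{\dist(\mathbf 1,V)} .$$
The distance in the numerator is at most $|B\mathbf 1|\le2\sqrt d\,R$. It is at least $1/|\lambda[R]|$, because $BV\perp\lambda[R]$ and $\langle B\mathbf 1,\lambda[R]\rangle=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmescape}}

Fix $0<\delta<1/2$ and $0<\eps<\delta$. Given $R_0$, let $G$ be the set of $\lambda\in\Delta_V$ which satisfy the hypotheses of the theorem and are such that, for all $R\ge R_0$, assertions (1)--(3) of Lemma \ref{lemorbit} hold together with
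\begin{equation}\label{eqgood}
\begin{gathered}
B_\alpha[R]\ge R^{1-\eps},\qquad R^{-1-\eps}\le\lambda_\alpha[R]\le R^{-1+\eps},\qquad\Jac(B[R]|V)\ge R^{\Theta-\eps},\\
|B[R]v_j|\le R^{\kappa_j+\eps},\qquad\max_{n\le2R}\ \sup|S_nv_j|\le R^{\kappa_j+\eps}.
\end{gathered}
\end{equation}
The basis $(v_j)$ may depend on $\lambda$. By Lemma \ref{lemorbit}, every $\lambda$ satisfying the hypotheses belongs to $G$ for some integer $R_0$.

For a large integer $N$, put $M=N^{1-\delta}$ and $L=N/M=N^\delta$. Let $\mathcal E_N$ be the set of $(\lambda,x)\in G\times(0,1)$ such that
\begin{equation}\label{eqbad}
|P_Vc_n(x)|\le M^{\kappa_k}\qquad\text{for some }n\in[N,2N].
\end{equation}
We write $A\lesssim A'$ if $A\le N^{C\eps}A'$ for all large $N$, where $C$ depends only on $d$ and the $\kappa_j$. We will show that the outer measure of $\mathcal E_N$ is $\lesssim L^{1-\Theta}$.

Let $(\lambda,x)\in\mathcal E_N$, and choose $n$ as in \eqref{eqbad}. Let $a$ and $b$ be the first and the last time in $[0,n]$ at which the orbit of $x$ is in $I[M]$. Then $a<2M$ and $n-b<2M$, so that $b-a\ge N/2$. The visits to $I[M]$ between these times form a segment $(y_0,\dots,y_p)$ of $T[M]$, with $p\lesssim L$. The \emph{class} of $(\lambda,x)$ is the pair formed by the path of $\lambda$ up to scale $M$ and the pattern of $(y_i)$. We count the classes, and then bound the measure of each.

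\smallskip
\emph{The number of paths.} None of the paths which occur is a proper initial part of another, so their cones are disjoint. By \eqref{eqgood}, the cone of the path of $\lambda\in G$ contains $\Pi(\lambda,M,\frac12M^{-1-\eps})$. This set is therefore contained in $\Delta_V$. Since $\Jac(B[M]|V)\le\prod|B[M]v_j|\lesssim M^\Theta$, Lemma \ref{lemvol} shows that its measure is $\gtrsim M^{-(d-k+\Theta)}$. Hence
\begin{equation}\label{eqpaths}
\#\{\text{paths}\}\lesssim M^{d-k+\Theta}.
\end{equation}

\emph{The number of patterns for a given path.} Let $c$ be the visit vector of $(y_i)$ for the map $T[M]$. One has
$$\langle B[M]v_j,c\rangle=S_nv_j(x)-S_av_j(x)-S_{n-b}v_j(T^bx).$$
By \eqref{eqgood} and \eqref{eqbad}, the vectors $\hat v_j=M^{-\kappa_j}B[M]v_j$ satisfy
$$|\langle\hat v_j,c\rangle|\le3M^\eps,\qquad|\hat v_j|\le M^\eps,\qquad|\hat v_1\wedge\dots\wedge\hat v_k|\ge M^{-\eps}.$$
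The last two bounds show that the smallest singular value of the matrix $(\hat v_1,\dots,\hat v_k)$ is $\gtrsim1$. So $c$ is at distance $\lesssim1$ from $(B[M]V)^\perp$. This subspace has dimension $d-k$ and depends only on the path. As $|c|\lesssim L$, there are $\lesssim L^{d-k}$ possible integer vectors $c$. By Lemma \ref{lempattern},
\begin{equation}\label{eqpatterns}
\#\{\text{patterns for a given path}\}\lesssim L^{d-k+2}.
\end{equation}

\emph{The length vectors in a given class.} Fix a pair $(\lambda,x)$ in the class, and let $(\lambda',x')$ be any other. The maps $T_\lambda[M]$ and $T_{\lambda'}[M]$ have the same combinatorial data. We apply Proposition \ref{propincr} to them and to their two segments, with the towers of $T_\lambda$ of scale $R=N^{1-\eps}\ge M$.

Both segments come from segments of the original maps of length at least $N/2$. By Lemma \ref{lemorbit}(2), we can take $\eta=N^{-1+\eps}$. By Lemma \ref{lemorbit}(1), the first segment contains a passage through each tower of scale $R$. By \eqref{eqgood}, $K\le2N/R^{1-\eps}+1\lesssim1$. Since the two paths agree up to scale $M$, the proposition gives
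$$\|\tB[R]^{-1}(\lambda'-\lambda)\|\lesssim N^{-1}.$$
By Lemma \ref{lemvol} and \eqref{eqgood}, all length vectors of the class lie in a set of measure
\begin{equation}\label{eqlengths}
\lesssim N^{-(d-k-1)}\,N^{-1}\,N^{-\Theta}=N^{-(d-k+\Theta)} .
\end{equation}

\emph{The points for a given class and length vector.} The point $y_0$ belongs to the interval $J$ of points of $I[M]$ which have the prescribed itinerary under $T[M]$. These points have a common itinerary under $T$ of length at least $N/2$. By Lemma \ref{lemorbit}(3), $J$ has length at most $N^{-1+\eps}$. As $x$ lies in $\bigcup_{0\le a<2M}T^{-a}J$, it is confined to a set of measure
\begin{equation}\label{eqpoints}
\lesssim M/N=L^{-1}.
\end{equation}

The conditions obtained on $\lambda'$, on the length of $J$ and on $x$ define a Borel set which contains the class, so Fubini's theorem applies. Multiplying \eqref{eqpaths}--\eqref{eqpoints}, we find that $\mathcal E_N$ has outer measure
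$$\lesssim M^{d-k+\Theta}\,L^{d-k+2}\,N^{-(d-k+\Theta)}\,L^{-1}=L^{1-\Theta}=N^{-\delta(\Theta-1)} .$$

Choose $\eps$ small compared with $\delta(\Theta-1)$. These bounds are then summable when $N$ runs over the powers of $2$. By the Borel--Cantelli lemma, almost every $(\lambda,x)$ with $\lambda\in G$ satisfies
$$\liminf_{n\to\infty}\frac{\log|P_Vc_n(x)|}{\log n}\ge(1-\delta)\kappa_k .$$
We take the union over $R_0$, and then let $\delta$ tend to $0$ along a sequence. This proves Theorem \ref{thmescape}.\qed

\section{Typical interval exchange maps and typical covers}

\subsection{The main theorem}\label{ssmain}

Fix $\rho$, and consider the space of marked translation surfaces of a given stratum. Equation \eqref{eqdrift} defines a submanifold which is linear in period coordinates and invariant under $GL^+(2,\R)$. Let $Z$ be one of its connected components, and let $\mathcal C$ be the component of the stratum which contains the image of $Z$. The exponents $\theta_j$ are those of $\mathcal C$. We call $Z$ \emph{special} if its image lies in a proper affine invariant submanifold of $\mathcal C$.

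\begin{theorem}\label{thmcover}
Assume that $k\le g-1$ and that $Z$ is not special; both conditions hold if $V$ is isotropic. For almost every $X\in Z$ and almost every direction, the linear flow on $\widetilde X$ has the following properties.
\begin{enumerate}
\item If $\Theta_{k+1}<1$, it is recurrent.
\item If $\Theta_{k+1}>1$, it is transient, and for almost every point $p$
$$\liminf_{t\to+\infty}\frac{\log\dist(p,\phi_tp)}{\log t}\ge\theta_{k+1},$$
with equality if $\Theta_k<1$.
\end{enumerate}
\end{theorem}

\subsection{Consequences of Birkhoff genericity}

Let $\Phi_t=\operatorname{diag}(e^t,e^{-t})$ be the Teichm\"uller flow. A surface $X$ is \emph{Birkhoff generic} if, after normalization of the area, its forward orbit is equidistributed for the Masur--Veech measure. Let $\|\chi\|_t$ be the Hodge norm of $\chi\in H^1(X,\R)$ on $\Phi_tX$. Recall that $|\frac d{dt}\log\|\chi\|_t|\le1$ \cite{Fo}.

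The next lemma is of a known type; compare \cite{Ki} and \cite{DHL}. We include a proof.

\begin{lemma}\label{lemgeneric}
Let $X$ be a Birkhoff generic suspension of $T_\lambda$, with $\lambda\in\Delta$. Then $T_\lambda$ is balanced. Moreover $|B[R]\chi|=R^{o(1)}\|\chi\|_{\log R}$, uniformly over nonzero $\chi\in H^1(X,\R)$.
\end{lemma}

\begin{proof}
By equidistribution there is a compact subset $\mathcal K$ of the stratum with the following property: for each large $t$, there is $t'=t+o(t)$ with $\Phi_{t'}X\in\mathcal K$. So all saddle connections of $\Phi_tX$ have length at least $e^{-o(t)}$. In particular $T_\lambda$ has no connection.

Suppose that two marked points are joined by a path made of a horizontal segment of length $\sigma\in(0,1]$ and of vertical segments of total length at most $H$, where $H\ge1$. This path has nonzero holonomy, and its length on $\Phi_tX$ is at most $2\sqrt{H\sigma}$ when $e^{2t}=H/\sigma$. Hence, for every $\eps>0$,
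\begin{equation}\label{eqsaddle}
\sigma\ge c_\eps H^{-1-\eps}.
\end{equation}

We use the notation of section \ref{sssusp} for the suspension at level $m$. The return times $h_\alpha$ are comparable to $B_\alpha(0,m)$. Put $\bar h=\max h_\alpha$. By \eqref{eqheight} and the signs of the $a_i$ and $b_i$,
\begin{itemize}
\item $|a_{\pi_t\alpha-1}|$ and $|b_{\pi_b\alpha-1}|$ are at most $h_\alpha$;
\item $|a_{\pi_t\alpha}|$ and $|b_{\pi_b\alpha}|$ are at most $h_\alpha$ if $\alpha$ is last in neither row;
\item $-h_{\alpha_b}<a_d=b_d<h_{\alpha_t}$.
\end{itemize}
So all $|a_i|$ and $|b_i|$ are at most $\bar h$, and \eqref{eqsaddle} gives $\lambda_\alpha(m)\ge\bar h^{-1-o(1)}$. As $\lambda_\alpha(m)\le1/B_\alpha(0,m)$, balance will follow once we show that $\min h_\alpha\ge\bar h^{1-o(1)}$.

Suppose that $\min h_\alpha\le\bar h^{1-\delta}$. Then for some $H\le\bar h$ the letters split into two nonempty sets: \emph{short} letters, with $h_\alpha\le H$, and \emph{tall} letters, with $h_\alpha\ge H\bar h^{\delta/d}$. Call an endpoint of the top or bottom partition \emph{low} if its $|a_i|$ or $|b_i|$ is at most $2H$. The origin is low, and so are the left endpoints of short intervals. The right endpoints of a short letter are low if it is last in neither row, and also if both last letters are short.

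There is a maximal run of consecutive tall intervals, in one of the rows, whose two endpoints are low. If both last letters are short, any run will do. If exactly one is short, take any run in the row which it ends. If both are tall, irreducibility gives a row in which a tall letter is followed by a short one; take the run which ends there.

The length of this run is $O(H^{-1}\bar h^{-\delta/d})$. For large $m$, this contradicts \eqref{eqsaddle} with $\eps<\delta/d$. So $T_\lambda$ is balanced.

Now let $t=\log R$. The coordinates of $B[R]\chi$ are the periods of $\chi$ on loops made of a vertical segment of length $O(R)$ and a horizontal segment of length at most $R^{-1+o(1)}$. These loops have length at most $R^{o(1)}$ on $\Phi_{t'}X$. Over $\mathcal K$, the period of a class on a loop is bounded by a constant times the Hodge norm of the class times the length of the loop. Hence $|B[R]\chi|\le R^{o(1)}\|\chi\|_t$.

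Conversely, let $*$ be the Hodge star of $\Phi_tX$. At any level, the intersection form is given by one of finitely many bilinear forms. Therefore
$$\|\chi\|_t^2=\Big|\int\chi\wedge*\chi\Big|\le C\,|B[R]\chi|\,|B[R](*\chi)|\le R^{o(1)}\,|B[R]\chi|\,\|\chi\|_t ,$$
which gives the opposite inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thmiem}}

The Teichm\"uller flow is ergodic \cite{Ma,Ve}. So, by Lemma \ref{lemgeneric}, almost every $T_\lambda$ is balanced. Choose a basis $v_1,\dots,v_{d-1}$ of $\lambda^\perp$ with $v_j\in F_{j+1}$ for $j<g$ and $v_j\in F_{g+1}$ for $j\ge g$. By Lemma \ref{lemorbit}, the Birkhoff sums of $v_j$ are at most $n^{\theta_{j+1}+o(1)}$ for $j<g$, and at most $n^{o(1)}$ for $j\ge g$. Since $\langle\mathbf 1,D_n\rangle=0$ and $\langle v_j,D_n\rangle=S_nv_j$, the norm $|D_n|$ is comparable to $\max_j|S_nv_j|$.

Part (1) now follows from Lemma \ref{lemrec}. In part (2), if $\Theta_{l-1}<1$, the same lemma shows that the first $l-2$ sums are simultaneously less than $1$ in absolute value for infinitely many $n$. At these times $|D_n|\le n^{\theta_l+o(1)}$.

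It remains to prove the lower bound. Consider the manifold of pairs $(\lambda,V)$, where $\lambda\in\Delta$ and $V\subset\lambda^\perp$ has dimension $l-1$. Its projections to $\Delta$ and to the Grassmannian are both submersions, so Fubini's theorem can be used in either order.

For almost every pair, $V\cap F_{l+1}=0$. By section \ref{ssLyap}, $V$ is then regular with exponents $\theta_2,\dots,\theta_l$: choose the orthonormal basis with $v_j\in V\cap F_{j+1}$, starting from the last vector. Applying Theorem \ref{thmescape} for each fixed $V$, we see that its conclusion holds for almost every pair. So for almost every $\lambda$ it holds for some $V\subset\lambda^\perp$. As $|D_n|\ge|P_VD_n|=|P_Vc_n|$, the lower bound follows.\qed

\subsection{Regularity for surfaces without drift}

For a fixed $\rho$, the surfaces without drift form a null set of the stratum, so Oseledets' theorem says nothing about them. We use the following results instead. Let $H_0$ be the bundle whose fiber is the symplectic complement of the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Its exponents are $\pm\theta_2,\dots,\pm\theta_g$. Condition \eqref{eqdrift} means that $V\subset H_0$.

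\begin{enumerate}
\item[(i)] Closures of $GL^+(2,\R)$-orbits are affine invariant submanifolds, and there are countably many of these \cite{EM,EMM}. The tangent space of such a submanifold projects to a symplectic subspace of absolute cohomology \cite{AEM}.
\item[(ii)] If the orbit of $X$ is dense in $\mathcal C$, then almost every rotation of $X$ is Birkhoff generic and Oseledets generic \cite{CE}. The latter means that the conclusions of Oseledets' theorem hold along the forward orbit, for the Hodge norm, with the exponents of $\mathcal C$.
\item[(iii)] For the $SL(2,\R)$-action on $\mathcal C$ with the Masur--Veech measure, the measurable algebraic hull of $H_0$ is the full group $Sp(2g-2,\R)$ \cite{EFW}.
\item[(iv)] Let $E$ be a log-integrable $SL(2,\R)$-equivariant vector bundle over an ergodic invariant probability measure, with no nonzero proper measurable invariant subbundle. Then every lift of this measure to $\mathbb P(E)$ which is invariant under the upper triangular subgroup is carried by the top Lyapunov subspace \cite{BEW}.
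\end{enumerate}

\begin{lemma}\label{lemdense}
If $V$ is isotropic, then $k\le g-1$ and $Z$ is not special. If $Z$ is not special, then almost every $X\in Z$ has dense orbit in $\mathcal C$.
\end{lemma}

\begin{proof}
An isotropic subspace of $H_0$ has dimension at most $g-1$. Suppose that $V$ is isotropic and that the image of $Z$ lies in an affine invariant submanifold $\mathcal M$. At some point, the tangent space of $\mathcal M$ contains that of $Z$. So it contains all purely relative classes, and its projection to absolute cohomology contains the symplectic complement of $V$. The symplectic complement of this projection is contained in $V$, and it is symplectic by (i). It is therefore zero, and $\mathcal M=\mathcal C$.

In general, the preimage in $Z$ of an affine invariant submanifold is locally a finite union of linear subspaces. As $Z$ is connected, this preimage is either null or all of $Z$. The second assertion follows from the countability in (i).
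\end{proof}

\begin{proposition}\label{propregular}
Under the assumptions of Theorem \ref{thmcover}, almost every $X\in Z$ is a suspension of a balanced i.e.m.\ for which $V$ is regular with exponents $\theta_2,\dots,\theta_{k+1}$.
\end{proposition}

\begin{proof}
The measure class of $Z$ is invariant under $SL(2,\R)$. By Lemma \ref{lemdense}, (ii) and Fubini's theorem, almost every $X\in Z$ is Birkhoff generic and Oseledets generic. Lemma \ref{lemgeneric} gives balance, and allows us to check regularity with the Hodge norm. (The normalization $\lambda\in\Delta$ is obtained by a homothety.)

The vectors of $H_0$ with exponent at most $\theta_{j+1}$ form a subspace of codimension $j-1$. Hence $V$ has an orthonormal basis with $\|v_j\|_t\le e^{(\theta_{j+1}+o(1))t}$. Let $\xi$ be a generator of $\bigwedge^kV$. By Oseledets genericity the limit
$$\Lambda(X)=\lim_{t\to+\infty}\frac1t\log\|\xi\|_t$$
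exists, and it is at most $\Theta_{k+1}$. We must show that it equals $\Theta_{k+1}$ almost everywhere.

Let $E$ be the primitive part of $\bigwedge^kH_0$. It corresponds to an irreducible representation of the symplectic group, so by (iii) it satisfies the assumption of (iv). Its top exponent is $\Theta_{k+1}$, because the top $k$ Lyapunov directions of $H_0$ span an isotropic subspace. Let $\xi_0$ be the component of $\xi$ in $E$ for the Lefschetz decomposition. This decomposition is equivariant and orthogonal for the Hodge norm, so $\|\xi_0\|_t\le\|\xi\|_t$.

We check that $\xi_0\ne0$. This is clear if $V$ is isotropic, since then $\xi_0=\xi$. In general write $V=V_1\oplus V_2$, where $V_1$ is the radical and $V_2$ is symplectic. Choose an isotropic $V'_1\subset H_0$ which is dual to $V_1$ and symplectically orthogonal to $V_2$. As $k\le g-1$, the symplectic complement of $V+V'_1$ in $H_0$ has dimension at least $\dim V_2$. So there is a linear map from $V_2$ to this complement which reverses the sign of the form. The sum of $V'_1$ and of the graph of this map is an isotropic $k$-plane, and its pairing with $V$ is nondegenerate. Thus $\xi$ pairs nontrivially with a primitive vector, and $\xi_0\neq0$.

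Let $U_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. For almost every $X\in Z$, the surface $U_sX$ is Birkhoff and Oseledets generic for almost every $s\in[0,1]$. Fix such an $X$, normalize its area, and consider the probability measures
$$\mu_t=\frac1t\int_0^t\!\!\int_0^1\delta_{\Phi_rU_s(X,[\xi_0])}\,ds\,dr$$
on $\mathbb P(E)$. Their projections converge to the Masur--Veech measure, and the fibers are compact. So a subsequence converges to a probability measure $\mu$. It is invariant under $\Phi_r$. It is also invariant under $U_{s'}$, because $U_{s'}\Phi_rU_s=\Phi_rU_{s+s'e^{-2r}}$. By (iv), $\mu$ is carried by the top Lyapunov subspace.

The logarithmic derivative of the Hodge norm along $\Phi_r$ is a bounded continuous function on $\mathbb P(E)$. Its integral for $\mu$ is therefore $\Theta_{k+1}$, by the ergodic theorem. Its integral for $\mu_t$ is
$$\frac1t\int_0^1\log\frac{\|\xi_0\|_{\Phi_tU_sX}}{\|\xi_0\|_{U_sX}}\,ds ,$$
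where the subscripts indicate the surface on which the norm is computed. By dominated convergence, $\int_0^1\Lambda(U_sX)\,ds\ge\Theta_{k+1}$. So $\Lambda(U_sX)=\Theta_{k+1}$ for almost every $s$, and Fubini's theorem concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmcover} and Corollary \ref{corZ2}}

The assertion about isotropic subspaces is in Lemma \ref{lemdense}. By rotation invariance and Fubini's theorem, it is enough to treat the vertical flow of almost every $X\in Z$. Up to a null set, $Z$ is covered by countably many charts of the form described in section \ref{sssusp}. In each chart it is an open set of pairs $(\lambda,\tau)\in V^\perp\times V^\perp$. Null sets of $\Delta_V$ therefore give null sets of $Z$.

Let $v_1,\dots,v_k$ be the basis given by Proposition \ref{propregular}. By Lemma \ref{lemorbit}, $\sup|S_nv_j|\le n^{\theta_{j+1}+o(1)}$. Moreover $|S_n\varphi|$ is comparable to $|P_Vc_n|$.

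If $\Theta_{k+1}<1$, Lemma \ref{lemrec} shows that, for almost every $x$, the integer vector $S_n\varphi(x)$ vanishes for infinitely many $n$. The skew product is then conservative, and the flow is recurrent.

If $\Theta_{k+1}>1$, Theorem \ref{thmescape} gives $|S_n\varphi(x)|\ge n^{\theta_{k+1}-o(1)}$ for almost every $x$. This is the inequality in (2). If moreover $\Theta_k<1$, we apply Lemma \ref{lemrec} to $v_1,\dots,v_{k-1}$. It gives infinitely many $n$ with $|S_n\varphi(x)|\le n^{\theta_{k+1}+o(1)}$, so equality holds. This proves Theorem \ref{thmcover}, and with it Theorem \ref{thmintro}.

Finally, in $\mathcal H^{hyp}(g-1,g-1)$ one has $\theta_1+\dots+\theta_g=(g+1)/2$ \cite{EKZ}. The numbers $\theta_2,\dots,\theta_g$ thus have mean $1/2$, and they are distinct \cite{AV}. For $g\ge4$ it follows that $\Theta_3=\theta_2+\theta_3>1$, while $\Theta_2=\theta_2<1$.

Take a surface with rational periods in this component. Its space $H_0$ is symplectic and defined over $\mathbb Q$, so it contains a rational isotropic plane $V$. A basis of the lattice of integer classes in $V$ defines a surjective homomorphism $\rho$ onto $\Z^2$, and the surface has no drift for $\rho$. Theorem \ref{thmcover}, applied to the component $Z$ which contains this surface, gives Corollary \ref{corZ2}.\qed

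\end{document}
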